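\documentclass[reqno,twoside,11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\sym}{\mathrm{sym}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\VK}{\mathrm{VK}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}
\title[Flexibility fails above $d/(2d-k)$]{Flexibility for isometric immersions fails above the exponent $d/(2d-k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Nash--Kuiper theorem for $d$-dimensional Riemannian manifolds in codimension $k<d$ fails in $\mathcal C^{1,\alpha}$ whenever $\alpha>d/(2d-k)$. The obstruction is of Borsuk--Ulam type, and it excludes an entire homotopy class of maps into a flat target. Thus flexibility with exponent $\alpha$ requires $k\geq(2-1/\alpha)d$, and in fixed codimension the optimal exponent is asymptotically at most $1/2$. For Euclidean targets we obtain the bound $d/(2d-2k)$ when $d>2k$ is odd. We also show that every convex integration stage for the Monge--Amp\`ere system obeys $2J/S\geq 1-k/d$.
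\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec_intro}

The aim of this paper is to bound from above the H\"older exponent of flexibility for isometric immersions, in every dimension $d$ and every codimension $k<d$. Convex integration has produced a long list of lower bounds. Inauen and Lewicka \cite{IL} recently showed that a stage for the Monge--Amp\`ere system, with derivative growth parameter $J$ and defect decay parameter $S$, yields flexibility in Riemannian targets up to the exponent $1/(1+2J/S)$. This raises the question of how large the exponent can become. We show that no method can take it beyond
\begin{equation}\label{ceiling}
\alpha_{d,k}\doteq\frac{d}{2d-k}.
\end{equation}
This equals Borisov's exponent $2/3$ for surfaces in three dimensions, reaches $1$ at $k=d$, and tends to the conjectured threshold $1/2$ as $k/d\to0$.

\medskip

\noindent Our first obstructions are global. The second aim of the paper is to show that the same number governs the local theory: it bounds the exponent of every stage as in \cite{IL}, and of every approximation theorem with control of the first derivatives.

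\subsection{Two PDE systems: (\ref{II}) and (\ref{VK})}
Let $(M,g)$ be a compact Riemannian manifold of dimension $d$, possibly with boundary, and let $(\mathcal U,\bar g)$ be a Riemannian manifold of dimension $d+k$. An isometric immersion is a $\mathcal C^1$ solution of:
\begin{equation}\tag{II}\label{II}
u^*\bar g=g\quad\mbox{ for }\;u:M\to\mathcal U.
\end{equation}
An immersion is \emph{strictly short} if $u^*\bar g<g$. By the Nash--Kuiper theorem \cite{Nash,Kuiper}, \cite[\S2.4.9]{GR}, every such immersion is a uniform limit of solutions to (\ref{II}), as soon as $k\geq1$. We denote by $\alpha^*(d,k)$ the supremum of those $\alpha<1$ for which the approximating solutions can be taken in $\mathcal C^{1,\alpha}$, for all smooth $(M,g)$, $(\mathcal U,\bar g)$ and all smooth strictly short immersions.

\medskip

\noindent The weak form of the Monge--Amp\`ere system \cite{lew_conv} on a domain $\omega\subset\R^d$ is the von K\'arm\'an system:
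\begin{equation}\tag{VK}\label{VK}
\VK(v,w)\doteq\frac12(\nabla v)^T\nabla v+\sym\nabla w=A\quad\mbox{ for }\;v:\omega\to\R^k,\quad w:\omega\to\R^d.
\end{equation}

\subsection{Main results of this paper}
We identify $\Sp^{d-1}\subset\R^d\subset\R^{d+k}$ and write $[z]=\{z,-z\}$.

\begin{theorem}\label{th_main}
Let $1\leq k<d$. Equip $M=\RP^{d-1}\times[-1,1]$ with a product metric $g=h+dt^2$, where $h$ is any smooth metric on $\RP^{d-1}$. Equip
$$\mathcal U=\big\{z\in\R^{d+k};\;0<|z|<1\big\}\big/(z\sim-z)$$
with the flat quotient metric. For small $\epsilon>0$, the map $u_\epsilon([y],t)=[\epsilon(2+t)y]$ is a strictly short embedding. If $\alpha>\alpha_{d,k}$, then no $\mathcal C^{1,\alpha}$ isometric immersion $M\to\mathcal U$ is homotopic to $u_\epsilon$.
\end{theorem}

\noindent Corollary \ref{cor_closed} gives an example with $M$ closed. Since uniformly close maps are homotopic, we get:

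\begin{corollary}\label{cor_main}
For $1\leq k<d$ there holds $\alpha^*(d,k)\leq d/(2d-k)$. In particular:
\begin{itemize}
\item[(i)] flexibility with an exponent $\alpha\in(1/2,1)$ requires $k\geq(2-1/\alpha)d$,
\item[(ii)] flexibility with every exponent $\alpha<1$ requires $k\geq d$,
\item[(iii)] $\limsup\alpha^*(d,k)\leq1/2$ as $k/d\to0$.
\end{itemize}
\end{corollary}

\noindent In the classical case of a Euclidean target, the same method applies with $2k$ in place of $k$:

\begin{theorem}\label{th_eucl}
Let $m$ be the largest odd integer not exceeding $d$, and let $1\leq k<m/2$. There exist a compact $d$-dimensional Riemannian manifold with boundary, and its smooth strictly short immersion into $\R^{d+k}$, which is not a uniform limit of $\mathcal C^{1,\alpha}$ isometric immersions for any $\alpha>m/(2m-2k)$.
\end{theorem}

\noindent The next two results concern contractible domains, where there is no topology to exploit. The stage (\ref{STA0}) is recalled in section \ref{sec_defi}.

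\begin{theorem}\label{th_stage}
Let $1\leq k<d$. If (\ref{STA0}) holds with parameters $J,S$, then:
$$\frac{2J}{S}\geq1-\frac kd,\qquad\mbox{that is:}\qquad\frac{1}{1+2J/S}\leq\alpha_{d,k}.$$
\end{theorem}

\begin{theorem}\label{th_local}
Let $1\leq k<d$. There exist a bounded convex domain $\omega\subset\R^d$ and $c>0$, for which the following holds with every $\alpha>\alpha_{d,k}$.
\begin{itemize}
\item[(i)] There are smooth $(v_n,w_n)$ on $\bar\omega$ with $\VK(v_n,w_n)<0$ and $\|\VK(v_n,w_n)\|_0\to0$, whose $\mathcal C^1$ distance from every $\mathcal C^{1,\alpha}$ solution of $\VK(v,w)=0$ is at least $c$.
\item[(ii)] There are smooth strictly short immersions $u_n:\bar\omega\to\R^{d+k}$ of the Euclidean metric, with $\|(\nabla u_n)^T\nabla u_n-\Id_d\|_0\to0$, whose $\mathcal C^1$ distance from every $\mathcal C^{1,\alpha}$ isometric immersion is at least $c$.
\end{itemize}
\end{theorem}

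\noindent Thus the estimate $\|u-u_n\|_1\leq C\|(\nabla u_n)^T\nabla u_n-g\|_0^{1/2}$, which accompanies flexibility in \cite[Theorem 1]{CDS}, cannot hold above $\alpha_{d,k}$.

\medskip

\noindent The mechanism is the following. If $\partial_t$ is a parallel vector field and $u$ is smooth, then $T=\partial_tu$ varies only in the $k$ normal directions. If $u\in\mathcal C^{1,\alpha}$ with $\alpha>1/2$, then over a cube of size $r$ the field $T$ varies by $r^\alpha$ in these directions and by only $r^{2\alpha}$ in all others. The same is true of the pair $(T,\,t-\langle u,T\rangle)$, which we call the \emph{front} of $u$. Its image therefore has zero $d$-dimensional measure when $\alpha>\alpha_{d,k}$. On the other hand, oddness of $T$ forces the image to meet a large family of affine subspaces of codimension $d-1$ in the variable $T$, and the length of the cylinder supplies one more condition on the last variable. The argument needs neither a bound on the H\"older norm nor any control of the tangent planes.

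\medskip

\noindent We do not determine $\alpha^*(d,k)$. We have no construction reaching $\alpha_{d,k}$, and since $\alpha_{d,k}>1/2$, our results do not decide whether flexibility holds for all $\alpha<1/2$. Theorems \ref{th_main} and \ref{th_eucl} provide particular counterexamples, rather than rigidity of arbitrary metrics.

\subsection{Prior developments in flexibility and rigidity}
The search for a critical exponent goes back to Borisov. The candidates $1/3$ and $1/2$ are discussed in \cite{Gromov17,DI,In}. Table \ref{taula} compares recent lower bounds on contractible domains with the bound obtained here.

\begin{table}[ht]
\centering
\begin{tabular}{||c|c|c|c||c||}
\hline
dimension & codimension & flexibility below & reference & upper bound\\ \hline
$2$ & $1$ & $1/3$ & \cite{CHI2} & $2/3$\\ \hline
$d$ & $1$ & $1/(2d-1)$ & \cite{In} & $d/(2d-1)$\\ \hline
$d$ & $k<d$ & $k/(k+d^2+d)$ & \cite{LL} & $d/(2d-k)$\\ \hline
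$d$ & $(d^2-d+2)/2$ & $1$ & \cite{CHIL} & $1$\\ \hline
\end{tabular}
\vspace{2mm}
\caption{Known exponents, and the upper bound (\ref{ceiling}).}\label{taula}
\end{table}

\noindent On the side of rigidity, positively curved surfaces in $\R^3$ are rigid for $\alpha>2/3$ by the work of Borisov and of Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}. Flat surfaces are developable in the same range \cite{DP}. Behr and Olbermann \cite{BO} studied the extrinsic curvature of even-dimensional hypersurfaces. De Lellis and Inauen \cite{DI} proved that $\mathcal C^{1,\alpha}$ isometric immersions with $\alpha>1/2$ preserve the Levi-Civita connection. This obstructs flexibility under prescribed boundary data \cite{DI,CI}. Without boundary data, we know of no published upper bound below $1$ for $k\geq2$.

\medskip

\noindent Several ingredients of our proofs come from elsewhere. Estimate (\ref{tang}) is a form of the observation in \cite{DI}, and rests on the commutator estimate of \cite{CET,CDS}. For smooth immersions, the bound $k$ on the rank of $T$ underlies the nonimmersion theorems of Tompkins \cite{To} and of Chern and Kuiper \cite{CK}. Playing a weighted dimension count against a topological intersection is Gromov's method for H\"older maps into Carnot groups \cite{GrCC,Pansu}. The stably parallelizable lens spaces used in section \ref{sec_eucl} are due to Ewing, Moolgavkar, Smith and Stong \cite{EMSS}.

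\subsection{Organization of the paper}
Section \ref{sec_defi} recalls two statements from the convex integration literature, and section \ref{sec_preli} gathers the analytic and topological tools. Part 1 contains the global results. We estimate the front in section \ref{sec_front}, and prove Theorems \ref{th_main} and \ref{th_eucl} in sections \ref{sec_main} and \ref{sec_eucl}. Part 2 contains the local results. We build a test configuration in section \ref{sec_test}, and prove Theorems \ref{th_stage} and \ref{th_local} in section \ref{sec_local}.

\section{Two stage formulations}\label{sec_defi}

The matrix $H_0\in\R^{d\times d}_{\sym}$ is positive definite, and $r_0\in(0,1)$; both are fixed in \cite{IL} in terms of $d$. The statement below is the stage of the same name in \cite{IL}, specialized to the unit ball and with some conclusions omitted. Theorem \ref{th_stage} therefore applies to the full version as well.
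\begin{equation}\tag{STA0}\label{STA0}
\left[\quad\begin{minipage}{12.3cm}
There exist $\delta_0,\sigma_0,C_0>0$ and $L\in\mathbb N$ with the following property. Let $0<\delta\leq\delta_0$, $\lambda\delta^{1/2}\geq1$, $\sigma\geq\sigma_0$. Let $A_0:\bar B_1\to\R^{d\times d}_\sym$ and $b_0^{pq}=b_0^{qp}:\bar B_1\to\R^k$ be smooth, with:
\begin{equation*}
\begin{split}
&\|A_0-\delta H_0\|_0\leq\tfrac{r_0}{2}\delta,\qquad\|\nabla^{(m)}A_0\|_0\leq\lambda^m\delta\quad\mbox{for }m=1\ldots L,\\
&\|\nabla^{(m)}b_0^{pq}\|_0\leq\lambda^{m+1}\delta^{1/2}\quad\mbox{for }m=0\ldots L.
\end{split}
\end{equation*}
Then there are $\tilde v,\tilde w$ of class $\mathcal C^2(\bar B_1)$, such that:
\begin{equation*}
\begin{split}
&\|\nabla\tilde v\|_0\leq C_0\delta^{1/2},\quad\|\nabla\tilde w\|_0\leq C_0\delta,\quad\|\nabla^2\tilde v\|_0\leq C_0\lambda\sigma^J\delta^{1/2},\\
&\big\|A_0+[\langle b_0^{pq},\tilde v\rangle]_{pq}-\VK(\tilde v,\tilde w)\big\|_0\leq C_0\delta/\sigma^S.
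\end{split}
\end{equation*}
\end{minipage}\quad\right]
\end{equation}

\noindent The second statement is a theorem, valid for all $d,k\geq1$; see \cite[Theorem 6.2]{lew_conv} and \cite[section 6]{IL}. Its constant is the same for all balls, by dilation.
\begin{equation}\tag{STA-INI0}\label{INI}
\left[\quad\begin{minipage}{11.7cm}
Let $A$ be a continuous, positive definite matrix field on a closed ball in $\R^d$, and let $\eta>0$. There are smooth $V,W$ with:
\begin{equation*}
\begin{split}
&\|V\|_0+\|W\|_0\leq\eta,\qquad\|A-\VK(V,W)\|_0\leq\eta,\\
&\|\nabla V\|_0\leq C\|A\|_0^{1/2},\qquad\|\nabla W\|_0\leq C\|A\|_0,
\end{split}
\end{equation*}
where $C$ depends only on $d,k$.
\end{minipage}\quad\right]
\end{equation}

\subsection{Notation}
We write $\|\cdot\|_m$ for the $\mathcal C^m$ norm, $[\cdot]_\alpha$ for the H\"older seminorm, and $\mathcal H^m$ for the Hausdorff measure. A subscript $l$ denotes convolution with a standard, radially symmetric mollifier supported in $B_l$. For $a,b\in\C^N$ we put $a\cdot b=\sum a_ib_i$. The constants $C$ may vary between lines.

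\section{Preliminary results}\label{sec_preli}

The first lemma states the commutator estimate of \cite{CET,CDS} and Young's inequality \cite{Young}.

\begin{lemma}\label{lem_an}
For $\alpha\in(0,1]$ and $a,b\in\mathcal C^{0,\alpha}$, at points whose $l$-neighbourhood lies in the domain:
\begin{equation}\label{comm}
\big|\nabla\big((ab)_l-a_lb_l\big)\big|\leq Cl^{2\alpha-1}[a]_\alpha[b]_\alpha.
\end{equation}
For $\alpha\in(1/2,1]$ and $a,b\in\mathcal C^1([0,1])$, there holds:
\begin{equation}\label{young}
\Big|\int_0^1\big(a(s)-a(0)\big)b'(s)\,\mathrm ds\Big|\leq C[a]_\alpha[b]_\alpha.
\end{equation}
\end{lemma}

\noindent The next lemma converts intersection properties into a lower bound for the measure.

\begin{lemma}\label{lem_hit}
Let $X\subset\R^n$, and let $\{\Sigma_\xi\}$ be subsets of $\R^n$ indexed by a probability space, each of which meets $X$. Assume that for all $a\in X$ and $\rho>0$, the set of $\xi$ with $\Sigma_\xi\cap B_\rho(a)\neq\emptyset$ is contained in an event of probability at most $C\rho^m$. Then $\mathcal H^m(X)>0$.
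\end{lemma}
\begin{proof}
If $\mathcal H^m(X)=0$, then $X$ is covered by countably many balls $B_{\rho_i}(a_i)$ with $a_i\in X$ and $C\sum\rho_i^m<1$. Hence some $\Sigma_\xi$ misses all these balls, which is a contradiction.
\end{proof}

\noindent We need two forms of the Borsuk--Ulam theorem.

\begin{lemma}\label{lem_BU}
(i) Let $d\geq2$, and let $F:\Sp^{d-1}\times[-1,1]\to\R^{d-1}$ and $f:\Sp^{d-1}\times[-1,1]\to\R$ be continuous. Assume that $F$ is odd and $f$ is even in the first variable, and that $f(\cdot,-1)<0<f(\cdot,1)$. Then $F$ and $f$ have a common zero.

\noindent(ii) A continuous map $\Sp^m\to\Sp^m$ that is equivariant for two free linear actions of $\Z_p$, with $p$ prime, is surjective.
\end{lemma}
\begin{proof}
Part (ii) is classical, as such a map is not null-homotopic \cite{Dold}. In (i), $F$ is a section of $\mathcal L^{\oplus(d-1)}$ over $\RP^{d-1}\times[-1,1]$, where $\mathcal L$ is the tautological line bundle. By approximation and compactness, we may assume that this section is smooth and transverse to the zero section, together with its restriction to the boundary. Its zero set is then a compact $1$-manifold.

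The number of endpoints on $\{t=-1\}$ is odd. Indeed, its parity is the same for all transverse sections over $\RP^{d-1}$, and the section $(y_1,\ldots,y_{d-1})$ has exactly one zero. Therefore some arc of the zero set joins $\{t=-1\}$ to $\{t=1\}$. The function $f$ vanishes somewhere on this arc.
\end{proof}

\noindent Finally, we recall Hirsch's theorem \cite{Hirsch}. If $\dim M<\dim\mathcal U$, and a continuous map $M\to\mathcal U$ is covered by a fibrewise injective bundle map $TM\to T\mathcal U$, then it is homotopic to a smooth immersion. In particular, a $d$-manifold with stably trivial tangent bundle immerses in $\R^{d+1}$.

\part{Global obstructions to flexibility for (\ref{II})}

\section{The front has measure zero}\label{sec_front}

This section contains the only use of the H\"older regularity in Part 1. We will take $j=1$ for Theorem \ref{th_main} and $j=2$ for Theorem \ref{th_eucl}.

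\begin{proposition}\label{prop_front}
Let $\Omega\subset\R^j\times\R^{d-j}$ be open, with coordinates $x=(t,y)$. Let $U\in\mathcal C^{1,\alpha}_{loc}(\Omega,\R^{d+k})$ be an immersion whose induced metric has the form:
$$g=dt_1^2+\ldots+dt_j^2+h,$$
where $h$ is a metric in the variables $y$, independent of $t$. Define the front:
$$\Gamma=(T_i,f_i)_{i=1\ldots j},\qquad\mbox{where }\;T_i=\partial_iU,\quad f_i=t_i-\langle U,T_i\rangle.$$
If $jk<m\leq d$ and $m/(2m-jk)<\alpha\leq1$, then $\mathcal H^m\big(\Gamma(\Omega\cap\Pi)\big)=0$ for every $m$-dimensional affine plane $\Pi$.
\end{proposition}
\begin{proof}
Note that $\alpha>1/2$. We fix a closed cube $Q\subset\Omega$, and allow constants to depend on $Q$ and $U$. Throughout, $i\leq j$ and $p,q\leq d$.

\smallskip

{\bf 1. (The mollified connection)} For small $l$, let $G=(\nabla U_l)^T\nabla U_l$. Since $g=(\nabla U)^T\nabla U$, estimate (\ref{comm}) gives $|\nabla(G-g_l)|\leq Cl^{2\alpha-1}$ on $Q$. The metric $g_l$ has the same product form as $g$, so that $\partial_ig_l=0$ and $(g_l)_{ip}=\delta_{ip}$. Therefore:
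\begin{equation}\label{conn}
2\big|\langle\partial_pT_{i,l},\partial_qU_l\rangle\big|=\big|\partial_iG_{pq}+\partial_pG_{iq}-\partial_qG_{ip}\big|\leq Cl^{2\alpha-1}\quad\mbox{ on }\,Q,
\end{equation}
where $T_{i,l}=\partial_iU_l$.

\smallskip

{\bf 2. (Tangential increments)} Fix $x,x_0\in Q$. Let $a(s)$ and $b(s)$ be the values of $\partial_qU_l$ and $T_{i,l}$ at $x_0+s(x-x_0)$. Then $[a]_\alpha+[b]_\alpha\leq C|x-x_0|^\alpha$, uniformly in $l$. By (\ref{conn}), the integral $\int_0^1\langle a,b'\rangle\,\mathrm ds$ tends to $0$ as $l\to0$. Applying (\ref{young}) and passing to the limit, we get:
\begin{equation}\label{tang}
\big|\langle\partial_qU(x_0),T_i(x)-T_i(x_0)\rangle\big|\leq C|x-x_0|^{2\alpha}.
\end{equation}
Let $N_0$ be the $k$-dimensional normal space of $U$ at $x_0$. Since $U$ is an immersion, (\ref{tang}) yields:
\begin{equation}\label{incT}
T_i(x)-T_i(x_0)=n_i+O(|x-x_0|^{2\alpha}),\qquad\mbox{with }\;n_i\in N_0,\quad|n_i|\leq C|x-x_0|^\alpha.
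\end{equation}

\smallskip

{\bf 3. (Increments of $f_i$)} Since $g_{ip}=\delta_{ip}$, we have $\langle\nabla U(x)(x-x_0),T_i(x)\rangle=t_i(x)-t_i(x_0)$. Hence:
\begin{equation}\label{incf}
\begin{split}
f_i(x)-f_i(x_0)&=-\langle U(x_0),T_i(x)-T_i(x_0)\rangle\\
&\qquad-\big\langle U(x)-U(x_0)-\nabla U(x)(x-x_0),T_i(x)\big\rangle\\
&=-\langle U(x_0),n_i\rangle+O(|x-x_0|^{2\alpha}),
\end{split}
\end{equation}
where we used (\ref{incT}) and $1+\alpha\geq2\alpha$.

\smallskip

{\bf 4. (Covering)} By (\ref{incT}) and (\ref{incf}), the set $\Gamma(Q\cap B_r(x_0))$ lies within distance $Cr^{2\alpha}$ of a ball of radius $Cr^\alpha$ in the $jk$-dimensional affine space:
$$\Gamma(x_0)+\big\{(n_i,-\langle U(x_0),n_i\rangle)_{i=1\ldots j};\;n_i\in N_0\big\}.$$
It is therefore covered by $Cr^{-\alpha jk}$ balls of radius $r^{2\alpha}$. Also, $Q\cap\Pi$ is covered by $Cr^{-m}$ balls $B_r(x_0)$ with centers in $Q$. Consequently:
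$$\mathcal H^m\big(\Gamma(Q\cap\Pi)\big)\leq C\liminf_{r\to0}\,r^{-m-\alpha jk+2\alpha m}=0.$$
Countably many such cubes cover $\Omega$, so the proof is complete.
\end{proof}

\section{Failure of flexibility in a flat target, and an example}\label{sec_main}

We first prove the obstruction for odd maps on the double cover.

\begin{proposition}\label{prop_odd}
Let $1\leq k<d$ and $\alpha>\alpha_{d,k}$. There is no $\mathcal C^{1,\alpha}$ immersion $U:\Sp^{d-1}\times[-1,1]\to\R^{d+k}$ that induces a product metric $h+dt^2$ and satisfies:
$$U(-y,t)=-U(y,t),\qquad\|U\|_0<1.$$
\end{proposition}
\begin{proof}
{\bf 1. (The front is small)} Suppose that such $U$ exists. Set $T=\partial_tU$ and $f=t-\langle U,T\rangle$, and let $X$ be the image of $\Sp^{d-1}\times(-1,1)$ under $(T,f)$. Proposition \ref{prop_front}, applied in finitely many charts with $j=1$ and $m=d$, gives $\mathcal H^d(X)=0$.

\smallskip

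{\bf 2. (The front is large)} Let $\kappa=1-\|U\|_0>0$. The field $T$ is odd in $y$, the function $f$ is even in $y$, and $|T|=1$. In particular:
$$f(\cdot,-1)\leq-\kappa,\qquad f(\cdot,1)\geq\kappa.$$
Choose independently $G_1,\ldots,G_{d-1}$ uniformly in the unit ball of $\R^{d+k}$, and $c$ uniformly in $(-\kappa,\kappa)$. For $\xi=(G_1,\ldots,G_{d-1},c)$, define:
$$\Sigma_\xi=\big\{(z,s)\in\R^{d+k}\times\R;\;\langle G_i,z\rangle=0\mbox{ for all }i,\;s=c\big\}.$$
Lemma \ref{lem_BU} (i), applied to $(\langle G_i,T\rangle)_{i<d}$ and $f-c$, provides a point at which $(T,f)\in\Sigma_\xi$. This point is interior because $|c|<\kappa$. Thus every $\Sigma_\xi$ meets $X$.

If $\Sigma_\xi$ meets $B_\rho((z_0,s_0))$, where $(z_0,s_0)\in X$, then:
$$|\langle G_i,z_0\rangle|\leq\rho\quad\mbox{for }i=1\ldots d-1,\qquad|c-s_0|\leq\rho.$$
These $d$ events are independent. Each has probability at most $C\rho$, since $|z_0|=1$. Lemma \ref{lem_hit} gives $\mathcal H^d(X)>0$, contradicting step 1.
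\end{proof}

\begin{proof}[Proof of Theorem \ref{th_main}]
The map $u_\epsilon$ is an embedding for $\epsilon<1/3$, and its induced metric is of order $\epsilon^2$. It lifts to the odd map $(y,t)\mapsto\epsilon(2+t)y$ on $\Sp^{d-1}\times[-1,1]$. A homotopy from $u_\epsilon$ to $u$ lifts as well. Each lifted map is nowhere zero and satisfies $U(-y,t)=\pm U(y,t)$, so the sign is constant along the homotopy. Hence $u$ has an odd lift $U$, and $\|U\|_0<1$ by compactness. If $u$ were a $\mathcal C^{1,\alpha}$ isometric immersion, then $U$ would contradict Proposition \ref{prop_odd}.
\end{proof}

\noindent The boundary of $M$ plays no essential role:

\begin{corollary}\label{cor_closed}
Let $1\leq k<d$ and $\alpha>\alpha_{d,k}$. Equip $M=\RP^{d-1}\times\Sp^1$ with any smooth product metric, and $\mathcal U=(\R^{d+k}\setminus\{0\})/(z\sim-z)$ with the flat metric. The homotopy class of $([y],\theta)\mapsto[y]$ contains smooth strictly short immersions, but no $\mathcal C^{1,\alpha}$ isometric immersion.
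\end{corollary}
\begin{proof}
We have $TM\cong T\RP^{d-1}\oplus\R\cong\mathcal L^{\oplus d}$, while the pullback of $T\mathcal U$ is $\mathcal L^{\oplus(d+k)}$. By Hirsch's theorem the class contains a smooth immersion, which becomes strictly short after a dilation of $\mathcal U$.

An isometric immersion in this class lifts to an odd and bounded map $U$ on $\Sp^{d-1}\times\R$, where $t\in\R$ is the arclength on $\Sp^1$. For $\Lambda>\|U\|_0$, Proposition \ref{prop_odd} applies to $(y,t)\mapsto U(y,\Lambda t)/\Lambda$.
\end{proof}

\begin{example}
The restriction $k<d$ is necessary in Theorem \ref{th_main}. For $k=d$ and $\rho\in(0,1)$, the smooth map:
$$U(y,t)=\rho\,\big(y\cos(t/\rho),\,y\sin(t/\rho)\big)\in\R^{2d}$$
is odd in $y$, and it induces the product of the round metric of radius $\rho$ with $dt^2$. It descends to an isometric immersion homotopic to $u_\epsilon$.
\end{example}

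\section{Failure of flexibility in Euclidean space}\label{sec_eucl}

In a Euclidean target, the symmetry must be carried by the parallel fields of the source. We replace the reflection by a rotation of a parallel $2$-plane, and choose its order so that the source still immerses in codimension one.

Write $m=2n+1$. Fix a prime $p\equiv1\pmod{n+1}$, and a positive integer $a$ of multiplicative order $n+1$ modulo $p$. Put $a_i=a^i$ and $\zeta=e^{2\pi\mathrm i/p}$. Summing geometric progressions gives:
\begin{equation}\label{powers}
\sum_{i=0}^na_i^{\,q}\equiv0\pmod p\quad\mbox{ for all }\;q=1\ldots n.
\end{equation}
The group $\Z_p$ acts on $\C^n\times\C$ through its generator:
$$(y,z)\mapsto(\zeta^{a_1}y_1,\ldots,\zeta^{a_n}y_n,\,\zeta z),$$
and the action is free away from the origin. Let $D\subset\C$ be the closed unit disc. We equip $\tilde M=\Sp^{2n-1}\times D$ with the product of the standard metrics, and set $M_0=\tilde M/\Z_p$. The following is a special case of \cite{EMSS}, and we include its short proof.

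\begin{lemma}\label{lem_lens}
The tangent bundle of $M_0$ is stably trivial.
\end{lemma}
\begin{proof}
Let $\mathcal E$ be the complex line bundle on $M_0$ associated with the character $\zeta$. Then $TM_0\oplus\R\cong\bigoplus_{i=0}^n\mathcal E^{a_i}$. Put $s=[\mathcal E]-1$ in the complex $K$-theory of $M_0$. Since $\dim M_0=2n+1$, the bundle $\mathcal E$ is pulled back from $\mathbb{CP}^n$, and so $s^{n+1}=0$.

Since $(1+s)^p=1$ and $p>n$, the binomial formula gives $ps\,(1+sP(s))=0$ for an integer polynomial $P$. The last factor is invertible, hence $ps=0$. For $1\leq q\leq n$, the expression $q!\binom{x}{q}$ is an integer polynomial of degree $q$ without constant term. By (\ref{powers}), $p$ therefore divides $\sum_i\binom{a_i}{q}$. We conclude that:
\[\sum_{i=0}^n[\mathcal E^{a_i}]-(n+1)=\sum_{q=1}^n\sum_{i=0}^n\binom{a_i}{q}s^q=0.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_eucl}]
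{\bf 1. (The short immersion and the front)} Let $M=M_0$ if $d=m$, and $M=M_0\times\Sp^1$ if $d=m+1$. By Lemma \ref{lem_lens} and Hirsch's theorem, $M$ immerses in $\R^{d+1}\subset\R^{d+k}$. After a dilation, the immersion is strictly short and takes values in $B_{1/8}$. It suffices to exclude a $\mathcal C^{1,\alpha}$ isometric immersion $u$ with $\|u\|_0\leq1/4$.

Suppose that $u$ exists. Let $U$ be its $\Z_p$-invariant lift to $\tilde M$, where for $d=m+1$ we first restrict $u$ to a slice $M_0\times\{\theta\}$. Writing $z=t_1+\mathrm it_2$, define:
$$T=\partial_{t_1}U+\mathrm i\,\partial_{t_2}U\in\C^{d+k},\qquad f=z-U\cdot T\in\C.$$
Both $T$ and $f$ are multiplied by $\zeta$ under the generator of $\Z_p$. Since $\partial_{t_1}U,\partial_{t_2}U$ are orthonormal, we have $|T|=\sqrt2$ and $|f-z|\leq1/4$. Let $X$ be the image of the interior of $\tilde M$ under $(T,f)$. Proposition \ref{prop_front}, applied to $u$ in charts with $j=2$, gives $\mathcal H^m(X)=0$.

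\smallskip

{\bf 2. (Intersections)} Choose independently $G_1,\ldots,G_n$ uniformly in the unit ball of $\C^{d+k}$, and $c$ uniformly in the ball of radius $1/4$. For $\xi=(G_1,\ldots,G_n,c)$, define:
$$\Sigma_\xi=\big\{(Z,s)\in\C^{d+k}\times\C;\;G_i\cdot Z=0\mbox{ for }i<n,\;\;G_n\cdot Z\in\R,\;\;s=c\cdot Z\big\}.$$
We claim that $\Sigma_\xi$ meets $X$. Consider the equivariant map:
$$\Phi=(G_1\cdot T,\ldots,G_n\cdot T,\,f-c\cdot T):\tilde M\to\C^{n+1},$$
where $\Z_p$ acts on the target by multiplication by $\zeta$. The boundary of $\bar B^{2n}\times D$ is equivariantly homeomorphic to $\Sp^m$, and it is the union of $\tilde M$ and $\bar B^{2n}\times\partial D$. We extend $\Phi$ to the second piece by:
$$\Phi(ry,z)=r\,\Phi(y,z)+(1-r)(0,\ldots,0,z)\quad\mbox{ for }\;r\in[0,1],\;|y|=|z|=1.$$
There, the last component of $\Phi$ differs from $z$ by at most $(1+\sqrt2)/4<1$, so it does not vanish.

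If $\Phi$ has no zero, then $\Phi/|\Phi|$ is surjective by Lemma \ref{lem_BU} (ii). In either case, $\Phi$ takes a value $(0,\ldots,0,\tau,0)$ with $\tau\geq0$. This can only happen in the interior of $\tilde M$, which proves the claim.

\smallskip

{\bf 3. (Conclusion)} If $\Sigma_\xi$ meets $B_\rho((Z_0,s_0))$, where $(Z_0,s_0)\in X$, then:
$$|G_i\cdot Z_0|\leq\rho\quad\mbox{for }i<n,\qquad|\mathrm{Im}(G_n\cdot Z_0)|\leq\rho,\qquad|s_0-c\cdot Z_0|\leq2\rho.$$
By independence and $|Z_0|=\sqrt2$, this has probability at most $C\rho^{2(n-1)}\cdot\rho\cdot\rho^2=C\rho^m$. Lemma \ref{lem_hit} gives $\mathcal H^m(X)>0$, contradicting step 1.
\end{proof}

\part{Local obstructions for (\ref{VK}) and (\ref{II})}

\section{A test configuration}\label{sec_test}

On a contractible domain, the role of symmetry is taken over by control of the first derivatives. We write $x=(x',x'')\in\R^k\times\R^{d-k}$, denote by $P''$ the orthogonal projection onto the second factor, and put $e=e_1+\ldots+e_k$. To a pair $(v,w)$ we associate the map:
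$$\Psi[v,w]=(\partial_ev,\,\partial_ew'')\in\R^k\times\R^{d-k}.$$

Let a constant $C_1>0$ be given, and set $K=\sqrt k\,(2C_1+|H_0|)$ and $R=K+3$. Fix a smooth, compactly supported $\chi:\R\to\R$ with $\chi(s)=s$ for $|s|\leq R+2$. For a small $\epsilon>0$, define:
\begin{equation}\label{data}
\begin{split}
&A=H_0-\epsilon\chi(x_1)P'',\qquad\Psi_0(x)=(x',\epsilon x''),\qquad E=\{x;\;|\Psi_0(x)|\leq R\},\\
&v_0=\tfrac12(x_1^2,\ldots,x_k^2),\qquad w_0=-\tfrac16(x_1^3,\ldots,x_k^3,0,\ldots,0)+\epsilon\big(x_1P''x-\tfrac12|x''|^2e_1\big).
\end{split}
\end{equation}
Direct differentiation gives $\VK(v_0,w_0)=\epsilon x_1P''$ and $\Psi[v_0,w_0]=\Psi_0$. Given $V,W$ with $\|\nabla V\|_0,\|\nabla W\|_0\leq C_1$, we set:
\begin{equation}\label{pert}
v=v_0+V,\qquad w=w_0-(\nabla v_0)^TV+W-H_0x.
\end{equation}
Since $v_0$ does not depend on $x''$, and $\chi(x_1)=x_1$ on $E+\bar B_2$, there holds on this set:
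\begin{equation}\label{prop_pert}
\VK(v,w)=-\Big(A+[\langle\partial_{pq}v_0,V\rangle]_{pq}-\VK(V,W)\Big),\qquad\big|\Psi[v,w]-\Psi_0\big|\leq K.
\end{equation}

\begin{lemma}\label{lem_jac}
(i) If $\Phi:E\to\R^d$ is continuous and $|\Phi-\Psi_0|\leq K+2$, then $B_1\subset\Phi(\mathrm{int}\,E)$.

\noindent(ii) If $(v,w)$ is smooth on $E$ and $|\Psi[v,w]-\Psi_0|\leq K+2$, then:
$$\|\nabla^2v\|_0^{\,k}\;\|\nabla\VK(v,w)\|_0^{\,d-k}\geq c_0,$$
where $c_0>0$ depends only on $d$ and $|E|$.
\end{lemma}
\begin{proof}
For $|z|<1$, the map $x\mapsto\Psi_0^{-1}\big(z+\Psi_0(x)-\Phi(x)\big)$ sends $E$ into its interior. Brouwer's theorem yields (i). For (ii), let $\mathcal D=\VK(v,w)$ and observe that:
$$\partial_{pq}w_s+\langle\partial_{pq}v,\partial_sv\rangle=\partial_p\mathcal D_{qs}+\partial_q\mathcal D_{ps}-\partial_s\mathcal D_{pq}.$$
Hence, each of the last $d-k$ rows $\nabla\partial_ew_s$ of $\nabla\Psi[v,w]$ is a linear combination of the first $k$ rows, up to a vector of length at most $C|\nabla\mathcal D|$. It follows that:
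$$\big|\det\nabla\Psi[v,w]\big|\leq C|\nabla^2v|^k|\nabla\mathcal D|^{d-k}.$$
By (i) and the area formula, the integral of the left hand side over $E$ is at least $|B_1|$.
\end{proof}

\section{Limits of the stage constructions}\label{sec_local}

\begin{proof}[Proof of Theorem \ref{th_stage}]
{\bf 1. (Applying the stage)} Take $C_1=C_0$ in section \ref{sec_test}. Choose $\epsilon$ so small that $\|A-H_0\|_0\leq r_0/2$ and $\|\nabla^{(m)}A\|_0\leq1$ for $m=1\ldots L$. Fix $\delta=\delta_0$, and fix $\lambda\geq\delta^{-1/2}$ with $E+\bar B_2\subset B_\lambda$. The data:
$$A_0(x)=\delta A(\lambda x),\qquad b_0^{pq}=\lambda\delta^{1/2}\partial_{pq}v_0$$
are admissible in (\ref{STA0}), because the vectors $\partial_{pq}v_0$ are constant and of length at most $1$. For $\sigma\geq\max\{\sigma_0,1\}$, take the resulting $\tilde v,\tilde w$ and put:
$$V(x)=\lambda\delta^{-1/2}\tilde v(x/\lambda),\qquad W(x)=\lambda\delta^{-1}\tilde w(x/\lambda).$$
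Then $\|\nabla V\|_0,\|\nabla W\|_0\leq C_0$. By (\ref{prop_pert}), the pair $(v,w)$ in (\ref{pert}) satisfies on $E+\bar B_2$:
$$|\nabla^2v|\leq C\sigma^J,\qquad|\VK(v,w)|\leq C\sigma^{-S},\qquad|\Psi[v,w]-\Psi_0|\leq K,$$
with $C$ independent of $\sigma$.

\smallskip

{\bf 2. (Mollification)} Let $l=\sigma^{-J-S/2}$. Since $\Psi_0$ is linear, we still have $|\Psi[v_l,w_l]-\Psi_0|\leq K$ on $E$. Estimate (\ref{comm}) with $\alpha=1$ gives:
$$|\nabla\VK(v_l,w_l)|\leq C\big(\sigma^{-S}l^{-1}+l\sigma^{2J}\big)\leq C\sigma^{J-S/2}\quad\mbox{ on }\,E.$$
By Lemma \ref{lem_jac} (ii) we obtain $c_0\leq C\sigma^{kJ+(d-k)(J-S/2)}$. Letting $\sigma\to\infty$ yields $dJ\geq(d-k)S/2$, as claimed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_local}]
{\bf 1. (The sequence $(v_n,w_n)$)} Take for $C_1$ the gradient bound that (\ref{INI}) provides for fields of norm at most $|H_0|+1$. Choose $\epsilon$ so small that $A$ in (\ref{data}) is positive definite and $\|A\|_0\leq|H_0|+1$. Let $\omega=E+B_1$.

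We apply (\ref{INI}) to $A$ with $\eta=1/n$, on a ball containing $E+\bar B_2$, and define $(v_n,w_n)$ by (\ref{pert}). This sequence is bounded in $\mathcal C^1(E+\bar B_2)$. By (\ref{prop_pert}), on the same set:
$$\|\VK(v_n,w_n)\|_0\to0,\qquad|\Psi[v_n,w_n]-\Psi_0|\leq K.$$
Subtracting $\eta_nx$ from $w_n$, with suitable $\eta_n\to0$, we may assume that $\VK(v_n,w_n)<0$. This does not change $\Psi[v_n,w_n]$, as $e''=0$.

\smallskip

{\bf 2. (Proof of (i))} Suppose that $(v,w)\in\mathcal C^{1,\alpha}(\bar\omega)$ solves $\VK(v,w)=0$, and that its $\mathcal C^1$ distance from some $(v_n,w_n)$ is less than $1/\sqrt k$. Then $|\Psi[v_l,w_l]-\Psi_0|\leq K+2$ on $E$ for all $l<1$. Moreover, $|\nabla^2v_l|\leq Cl^{\alpha-1}$, and $|\nabla\VK(v_l,w_l)|\leq Cl^{2\alpha-1}$ by (\ref{comm}). Lemma \ref{lem_jac} (ii) gives:
$$c_0\leq Cl^{k(\alpha-1)+(d-k)(2\alpha-1)}=Cl^{(2d-k)\alpha-d},$$
which is false for small $l$.

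\smallskip

{\bf 3. (Passing from (\ref{VK}) to (\ref{II}))} We split the in-plane displacement equally between the source and the target, as in Cohn-Vossen's averaging of isometric surfaces. For $\tau\in(0,1)$, set:
$$Y_n(x)=x-\tfrac{\tau^2}{2}w_n(x),\qquad U_n(x)=\big(x+\tfrac{\tau^2}{2}w_n(x),\,\tau v_n(x)\big).$$
There holds the exact identity:
\begin{equation}\label{exact}
(\nabla U_n)^T\nabla U_n-(\nabla Y_n)^T\nabla Y_n=2\tau^2\,\VK(v_n,w_n).
\end{equation}
For small $\tau$, independent of $n$, the map $Y_n$ is a diffeomorphism of the convex set $E+\bar B_2$ onto a set containing $\bar\omega$, and $\|Y_n-id\|_1\leq C\tau^2$. Define $u_n=U_n\circ Y_n^{-1}$ on $\bar\omega$. By (\ref{exact}), these immersions are strictly short and their defects converge to $0$. Further:
$$(\nabla u_n)\circ Y_n=\big(\Id_d+\tau^2\nabla w_n+O(\tau^4),\;\tau\nabla v_n+O(\tau^3)\big),$$
uniformly in $n$. Consider the linear map:
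$$\Lambda:\R^k\times\R^{d-k}\times\R^k\to\R^d,\qquad\Lambda(z',z'',z^\perp)=(z^\perp/\tau,\,z''/\tau^2).$$
Then $\Lambda\partial_eu_n=\Psi[v_n,w_n]\circ Y_n^{-1}+O(\tau^2)$. We fix $\tau$ so small that $|\Lambda\partial_eu_n-\Psi_0|\leq K+1$ on $E$, for all $n$.

\smallskip

{\bf 4. (Proof of (ii))} Suppose that $u\in\mathcal C^{1,\alpha}(\bar\omega,\R^{d+k})$ is isometric, and that $\|u-u_n\|_1<\tau^2/\sqrt k$ for some $n$. Then $|\Lambda\partial_eu-\Psi_0|\leq K+2$ on $E$. By Lemma \ref{lem_jac} (i), the set $\Lambda\partial_eu(\omega)$ contains $B_1$.

On the other hand, Proposition \ref{prop_front} applies with $j=1$ and $m=d$, in orthonormal coordinates whose first axis is parallel to $e$. It gives $\mathcal H^d(\partial_eu(\omega))=0$, a contradiction. Thus both (i) and (ii) hold with $c=\tau^2/\sqrt k$.
\end{proof}

\end{document}
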